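# COVERING SPACES OF 3-ORBIFOLDS IN EVERY DEGREE

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $O$ be a finite-volume hyperbolic 3-orbifold, possibly a manifold. We prove that every finite simple group of sufficiently large rank is a quotient of $\pi_1(O)$. In particular, $\pi_1(O)$ surjects onto all but finitely many alternating groups, which is the 3-dimensional analogue of Higman's conjecture on Fuchsian groups. It also surjects onto ${\rm SL}(n,\mathbb Z)$ for all large $n$. We show that $O$ has connected covers of every sufficiently large degree $n$, and that at least $n^{cn}$ of them have first Betti number at least $cn$, where $c>0$ depends only on $O$. So a closed hyperbolic 3-manifold has Haken covers in all but finitely many degrees. The results apply even to non-Haken homology spheres. The proof combines the theorems of Agol, Wise and Kahn–Markovic with methods from permutation group theory.

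## 1. Introduction

How many covers of degree $n$ does a hyperbolic 3-manifold have, and what do they look like? Lackenby [14] studied this for hyperbolic 3-orbifolds with non-empty singular locus. He showed that the number of covers of degree at most $n$ is at least exponential in $n$, and he found towers in which mod $p$ homology grows linearly. He also conjectured that the fundamental group is *large*: some finite index subgroup maps onto a non-abelian free group. This is now known for every finite-volume hyperbolic 3-orbifold, by the work of Agol [1] and Wise [25]. Hence there are at least $n^{cn}$ covers of degree at most $n$.

However, the covers supplied by largeness all factor through one fixed cover. Their degrees are multiples of a fixed integer, and in general their monodromy is imprimitive. Largeness says little about the quotients of the group itself. For example, $F_2\wr(\mathbb Z/2)$ is large but has no non-abelian simple quotient.

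The standard source of simple quotients of a hyperbolic 3-manifold group is its holonomy. Long and Reid [17] used this to obtain infinitely many quotients ${\rm PSL}(2,p)$. As far as we know, it has been open whether every such group has infinitely many alternating quotients, or even subgroups of infinitely many prime indices. Our main result settles this in a strong form. The *rank* of $A_n$ is $n$, and the rank of a simple group of Lie type is its Lie rank. All other finite simple groups are given rank zero.

**Theorem 1.1.** *Let $O$ be a finite-volume hyperbolic 3-orbifold. Then there is an $r$ such that $\pi_1(O)$ surjects onto every finite simple group of rank at least $r$. Given finitely many non-trivial elements of $\pi_1(O)$, one can ensure, after increasing $r$, that they all have non-trivial image.*

Applying the last statement to the finitely many conjugacy classes of torsion elements, we see that every finite simple group of large rank is the covering group of a regular manifold cover of $O$.

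Higman conjectured that a Fuchsian lattice surjects onto all but finitely many alternating groups. Following work of Conder [6] and others, this was proved by Everitt [10]. Liebeck and Shalev gave a second proof [15] and studied quotients of Lie type [16]. These arguments depend on the explicit presentations of Fuchsian groups. Alternating quotients are also known for free groups [24] and many right-angled Coxeter groups [4], which split as graphs of groups. The groups in Theorem 1.1 need not split at all. One may also compare the theorem of Dunfield and Thurston [9] that, for fixed $n$, a definite proportion of random 3-manifolds have no $A_n$ quotient.

The construction gives the following information about covers of degree exactly $n$.

**Theorem 1.2.** *Let $O$ be a finite-volume hyperbolic 3-orbifold. There is a $c>0$ such that, for every sufficiently large $n$, there are at least $n^{cn}$ inequivalent connected covers $\tilde O\to O$ of degree $n$ for which*

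*(i) the monodromy group is $A_n$;*

*(ii) $\pi_1(\tilde O)$ surjects onto a free group of rank at least $cn$.*

Both bounds are sharp up to the value of $c$. Indeed, a group with $k$ generators has at most $n^{kn}$ actions on $n$ points, and its subgroups of index $n$ are generated by $kn$ elements. Since an irreducible orientable 3-manifold with positive first Betti number is Haken, we obtain a strengthening of the Virtually Haken Theorem.

**Corollary 1.3.** *A closed orientable hyperbolic 3-manifold has a connected Haken cover of degree $n$ for all but finitely many $n$.*

The method also produces infinite quotients. Let ${\rm EL}_n(R)$ be the group generated by the elementary $n\times n$ matrices over a ring $R$.

**Theorem 1.4.** *Let $O$ be a finite-volume hyperbolic 3-orbifold, and let $R$ be a non-zero finitely generated ring with unit. Then $\pi_1(O)$ surjects onto ${\rm EL}_n(R)$ for all sufficiently large $n$. In particular, it surjects onto ${\rm SL}(n,\mathbb Z)$ for all sufficiently large $n$.*

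For the $(2,3,7)$ triangle group, the corresponding statement is due to Lucchini, Tamburini and Wilson [19]. Our last result covers the remaining geometries.

**Theorem 1.5.** *Let $O$ be a closed orientable geometric 3-orbifold. If its geometry is $\mathbb H^3$, $\mathbb H^2\times\mathbb E$ or $\widetilde{{\rm PSL}_2(\mathbb R)}$, then $\pi_1(O)$ surjects onto every finite simple group of sufficiently large rank. Otherwise, it has only finitely many non-abelian finite simple quotients.*

The basic operation in the proof is to cut several covers along lifts of one immersed surface and to reglue them. This is a 3-dimensional form of Higman's composition of coset diagrams along 'handles' ([6], [10], [19]). Its linear version is a form of bending [12]. Degrees add under this operation, so the first task is to find covers of coprime degrees containing the same non-separating surface. This is done in Section 3. The second task is to identify the monodromy group, which is done in Sections 4 and 5. As in [6], [10] and [24], alternating groups are recognised using a theorem of Jordan.

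We use the language of orbifolds and their covers as in [21], and that of Kleinian groups as in [20].

## 2. Cutting and regluing covering spaces

Until Section 6, we write $O=\Gamma\backslash\mathbb H^3$. We fix a torsion-free, orientation-preserving, finite index normal subgroup $\Gamma_0$ of $\Gamma$. The following theorem is the only input from 3-manifold theory.

**Theorem 2.1.** *(i) Every convex cocompact subgroup of $\Gamma_0$ is a retract of a finite index subgroup. In particular, it is an intersection of finite index subgroups.*

*(ii) $\Gamma_0$ contains a quasi-Fuchsian closed orientable surface group.*

Part (i) follows from [1] and [25], together with [11] and [5]; see [2] for an account. Part (ii) is due to Kahn and Markovic [13] in the closed case. For the cusped case, see [7].

We also use two standard facts. Firstly, the pairs of fixed points of loxodromic elements of a lattice are dense in $S^2_\infty\times S^2_\infty$. Secondly, the Klein–Maskit combination theorems [20], applied to convex cocompact groups and half-spaces with disjoint closures, yield convex cocompact free products. Below, disjointness of half-spaces always includes disjointness at infinity.

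A $\Gamma$-set $\Omega$ determines a cover $O_\Omega=\Gamma\backslash(\mathbb H^3\times\Omega)$, which is connected exactly when $\Omega$ is transitive. We call a finite cover *even* if $\Gamma$ acts by even permutations.

A *piece* is a compact set $Z=D\backslash\tilde Z$, where $D\le\Gamma_0$ is convex cocompact with non-empty domain of discontinuity, and $\tilde Z\subset\mathbb H^3$ is closed, path-connected and $D$-invariant. We allow $D=1$. Each point $x\in\Omega$ fixed by $D$ gives a lift $Z\to O_\Omega$. Put
$$T(Z)=\{\gamma\in\Gamma-D:\ \gamma\tilde Z\cap\tilde Z\ne\emptyset\}.$$
This is a finite union of double cosets $D\gamma D$. The lift is *embedded* if no element of $T(Z)$ fixes $x$. Equivalently, it is injective and misses the singular locus.

For example, given $h\neq1$ in $\Gamma$, take $D=1$ and let $\tilde Z$ be a geodesic segment from a point to its image under $h$. We call this piece an *arc for $h$*. If it embeds in $O_\Omega$, then $h$ acts non-trivially on $\Omega$.

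**Lemma 2.2.** *Any finite list of pieces has disjoint embedded lifts in some connected finite cover of $O$.*

*Proof.* Let the pieces be $D_i\backslash\tilde Z_i$. Near a point of the domain of discontinuity of $D_i$, choose a half-space that is disjoint from $\tilde Z_i$ and from its own translates under $D_i-\{1\}$. Let $\Pi_i$ be the opposite half-space. Then $\tilde Z_i\subset\Pi_i$, and each non-trivial element of $D_i$ sends the complement of $\Pi_i$ into $\Pi_i$.

We may translate each piece by an element of $\Gamma$, since this does not change its map to $O$. Using high powers of suitable loxodromic elements, we make the $\Pi_i$ pairwise disjoint. The groups $D_i$ then generate a convex cocompact free product $D$. By ping-pong, if $w\in D$ and $w\tilde Z_j$ meets $\tilde Z_i$, then $i=j$ and $w\in D_i$.

The elements $\gamma\in\Gamma-D$ for which some $\gamma\tilde Z_j$ meets some $\tilde Z_i$ lie in finitely many double cosets of $D$. By Theorem 2.1(i), some finite index subgroup contains $D$ and misses these double cosets. It gives the required cover. $\square$

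By a *surface*, we mean a piece $S=H\backslash\tilde S$, where $H$ is as in Theorem 2.1(ii) and $\tilde S$ is a transversely oriented, properly embedded smooth plane. Its *sheets* are the planes $\gamma\tilde S$, indexed by the cosets $\gamma H$. They form a locally finite family. We use a basepoint $o\in\mathbb H^3$ that has trivial stabiliser and lies on no sheet. The signed number of sheets crossed by a path from $o$ to $\gamma o$ defines a homomorphism $\iota_S\colon\Gamma\to\mathbb Z$. Replacing $H$ by a subgroup of index $k$ multiplies $\iota_S$ by $k$.

A *handle* is a piece containing an embedded surface $S$, for which $\iota_S$ takes only even values, together with a loop that has non-zero algebraic intersection with $S$.

Suppose that several handles embed disjointly in a connected cover. Then the union of their surfaces has connected complement. For otherwise some surface would have exactly one side in a given complementary component, and the loop in its handle would have zero algebraic intersection with it.

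**Lemma 2.3.** *There is a handle $D_0\backslash\tilde Z$ such that $D\backslash\tilde Z$ is a handle for every finite index subgroup $D$ of $D_0$.*

*Proof.* Let $S=H\backslash\tilde S$ be a double cover of a surface, so that $\iota_S$ is even. Choose a loxodromic $t\in\Gamma_0$ with one fixed point in each component of the domain of discontinuity of $H$. After replacing $t$ by a power, there are half-spaces $\Pi^\pm$ about these points such that $t$ sends the exterior of $\Pi^-$ onto the interior of $\Pi^+$. We may assume that the half-spaces $h\Pi^\pm$, for $h\in H$, are disjoint from each other and from $\tilde S$.

Let $D_0=H*\langle t\rangle$. For $w\in D_0-H$, the plane $w\tilde S$ lies inside some $h\Pi^\pm$. So $S$ embeds in $D_0\backslash\mathbb H^3$. Join a point $z\in\partial\Pi^-$ to $tz$ by an arc that misses the interiors of all these half-spaces. The arc has algebraic intersection $\pm1$ with $\tilde S$, and it meets no other $D_0$-translate of $\tilde S$. Let $\tilde Z$ be the union of the $D_0$-translates of $\tilde S$ and of the arc.

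If $t^k\in D$ with $k\geq1$, then $k$ consecutive translates of the arc project to a loop in $D\backslash\tilde Z$. Each of them crosses one sheet, always with the same sign. So the loop has non-zero algebraic intersection with $(H\cap D)\backslash\tilde S$. $\square$

We now describe the regluing operation. Let $\Omega$ be a finite $\Gamma$-set. Attach to each $x\in\Omega$ a module $V_x$ that depends only on the orbit of $x$. Let $V=\bigoplus_xV_x$, and let $\rho_0$ be the action of $\Gamma$ that permutes the summands. We also allow the $V_x$ to be sets, in which case sums are disjoint unions.

A *gate* consists of a surface $S=H\backslash\tilde S$, embedded lifts of $S$ at points $x_1,\dots,x_s$, and an automorphism $g$ of $V_{x_1}\oplus\dots\oplus V_{x_s}$. Extend $g$ by the identity on the other summands. It commutes with $\rho_0(H)$, so we may label the sheet $\gamma\tilde S$ by $\rho_0(\gamma)g\rho_0(\gamma)^{-1}$.

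Take finitely many gates, all of whose lifts are pairwise disjoint. For a path $\alpha$ in $\mathbb H^3$ transverse to the sheets, let $\tau(\alpha)$ be the product, from left to right, of the labels of the sheets that it crosses. A label is inverted when the crossing is negative.

**Proposition 2.4.** *The automorphism $\tau(\alpha)$ depends only on the endpoints of $\alpha$, and*
$$\rho(\gamma)=\tau(o,\gamma o)\,\rho_0(\gamma)\tag{1}$$
*defines an action of $\Gamma$ on $V$.*

*Proof.* Since the lifts are embedded and disjoint, two different sheets that meet have labels supported on disjoint sets of summands. These labels commute. Every point has a neighbourhood meeting only the sheets through that point, and there $\tau$ depends only on endpoints. As $\mathbb H^3$ is simply connected, the same holds globally. Finally, $\tau(\gamma\alpha)=\rho_0(\gamma)\tau(\alpha)\rho_0(\gamma)^{-1}$, which implies that $\rho$ is a homomorphism. $\square$

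When the $V_x$ are sets, $\rho$ is the monodromy of the cover obtained by cutting along the lifts and regluing as the gates prescribe. An embedded piece that is disjoint from these lifts remains embedded in the new cover. If $V$ is a finite set and each $\iota_S$ is even, then (1) shows that $\rho(\gamma)$ and $\rho_0(\gamma)$ have the same sign.

## 3. Covering spaces of every large degree

In this section, we improve Lemma 2.2 by prescribing the degree.

**Theorem 3.1.** *Given a finite list of pieces, for every sufficiently large $n$ there is a connected even cover of $O$ of degree $n$ in which they have disjoint embedded lifts.*

The main step is the following.

**Proposition 3.2.** *There is a handle $Z$ such that, for every sufficiently large prime $\ell$, it embeds in a connected cover of $O$ whose degree is a power of $\ell$.*

We quote a classical theorem of Jordan, together with its infinite version, which is due to Wielandt. See Section 3.3 of [8].

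**Theorem 3.3.** *Let $G$ be a primitive permutation group containing a non-trivial element that moves at most $s$ points, where $s$ is finite. If the degree of $G$ is infinite, or is finite and sufficiently large in terms of $s$, then $G$ contains every even permutation of finite support.*

*Proof of Proposition 3.2.* Let $Z_0=D_0\backslash\tilde Z$ be the handle from Lemma 2.3, and let $T$ be a set of representatives for the double cosets in $T(Z_0)$.

*Step 1: a cohomology class that is moved by $T$.* Choose a loxodromic $\delta\in\Gamma_0$, with fixed points $\delta^\pm$, such that the points $\gamma\delta^\pm$, for $\gamma\in T\cup\{1\}$, lie in distinct $D_0$-orbits in the domain of discontinuity of $D_0$. This is an open condition on the pair $(\delta^+,\delta^-)$. It can be met, since the cosets $D_0\gamma$ are distinct, and so it fails only on a countable union of nowhere dense sets.

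Replace $\delta$ by a high power. Then $D_0$ and the cyclic groups $\langle\gamma\delta\gamma^{-1}\rangle$ generate a convex cocompact free product. By Theorem 2.1(i), it lies in a finite index subgroup $J\le\Gamma_0$ that has a homomorphism $\psi\colon J\to\mathbb Z$ with
$$\psi(D_0)=0,\qquad\psi(\delta)=1,\qquad\psi(\gamma\delta\gamma^{-1})=0\quad(\gamma\in T).$$
In particular, $J$ misses $T$. So $Z_0$ embeds in $M=J\backslash\mathbb H^3$.

Let $K$ be the intersection of the conjugates of $J$ in $\Gamma$. Put $D=D_0\cap K$ and $Z=D\backslash\tilde Z$. This is the required handle. Note that
$$T(Z)=T(Z_0)\cup(D_0-D).$$
Let $s$ be the number of double cosets of $D$ in $T(Z)$.

*Step 2: an alternating quotient of $K$.* Fix representatives for $\Gamma/K$, including $1$. For each representative $g$, the translate $gDg^{-1}\backslash g\tilde Z$ is a piece for the lattice $J$. Apply Lemma 2.2 to $M$. We obtain a connected cover $Y\to M$ containing, disjointly, $s+1$ embedded lifts of each of these translates, an embedded lift of $Z_0$, and an embedded arc for a non-trivial element $u\in[K,K]$.

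The $m$-fold cyclic cover of $M$ determined by $\psi$ also contains an embedded lift of $Z_0$. Cut this cover and $Y$ along the surfaces in their copies of $Z_0$, and reglue crosswise. The result is a connected cover of $M$. Choose $m$ so that its degree is $\ell$, and let $\sigma\colon J\to S_\ell$ be its monodromy.

For fixed $\gamma\in J$, formula (1) shows that $\sigma(\gamma)$ agrees with translation by $\psi(\gamma)$ on $\mathbb Z/m$, except at a number of points that is bounded independently of $\ell$. So $\sigma(u)$ has bounded support. It is non-trivial, because of the arc. A transitive group of prime degree is primitive. Hence $\sigma(J)\geq A_\ell$ for large $\ell$, by Theorem 3.3. The non-trivial normal subgroup $\sigma(K)$ therefore contains $A_\ell$ too.

Let $\Gamma'$ be the set of $g\in\Gamma$ for which $\kappa\mapsto\sigma(g\kappa g^{-1})$ is conjugate in $S_\ell$ to $\sigma|_K$. It is a subgroup containing $J$. The conjugating permutation is unique, so $\sigma$ extends to a homomorphism $\Gamma'\to S_\ell$.

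Fix $k\geq1$ with $\delta^k\in K$. Then $\sigma(\delta^k)$ fixes boundedly many points, whereas $\sigma(\gamma\delta^k\gamma^{-1})$ moves boundedly many points for $\gamma\in T$. So, for large $\ell$, the group $\Gamma'$ misses $T$. As it contains $D_0$, it misses $T(Z_0)$.

*Step 3: co-induction.* Define a $\Gamma$-set by
$$\Omega=\{v\colon\Gamma\to\{1,\dots,\ell\}\ :\ v(g'g)=\sigma(g')v(g)\text{ for all }g'\in\Gamma',\ g\in\Gamma\},\qquad(\gamma v)(g)=v(g\gamma).$$
From our fixed representatives, choose representatives $g_1=1,g_2,\dots,g_d$ for $\Gamma'\backslash\Gamma$. The values $v(g_i)$ are free coordinates on $\Omega$, so $|\Omega|=\ell^d$. The group $K$ acts on the $i$th coordinate by $\sigma_i(\kappa)=\sigma(g_i\kappa g_i^{-1})$. By the definition of $\Gamma'$, no two of the $\sigma_i$ are conjugate.

Each $\sigma_i$ maps $[K,K]$ onto $A_\ell$. We claim that these surjections have distinct kernels. Otherwise, since ${\rm Aut}(A_\ell)=S_\ell$, some $\sigma_i$ would agree on $[K,K]$ with a conjugate of another $\sigma_j$. The two would then agree on $K$, because $A_\ell$ has trivial centraliser in $S_\ell$. This proves the claim. As $A_\ell$ is non-abelian and simple, $[K,K]$ maps onto $(A_\ell)^d$. Hence $\Omega$ is transitive.

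It remains to embed $Z$. For each $i$, Step 2 provides $s+1$ points fixed by $\sigma(g_iDg_i^{-1})$. Choose the values $v(g_i)$ from among these, independently and uniformly at random. Then $D$ fixes $v$.

An element of $D_0-D$ moves $v$, because it moves the point $v(1)$, which comes from an embedded lift of $Z$ over $M$. An element $\gamma\in T(Z_0)$ has the form $g'g_i$, with $g'\in\Gamma'$ and $i\ne1$. If it fixes $v$, then $v(1)=\sigma(g')v(g_i)$. This has probability at most $1/(s+1)$. There are at most $s$ double cosets to avoid. So some choice of $v$ is fixed by no element of $T(Z)$. $\square$

*Proof of Theorem 3.1.* Let $\Omega_\ell$ be the transitive $\Gamma$-sets from Proposition 3.2. There are only finitely many homomorphisms $\Gamma\to\{\pm1\}$. So we can find four odd primes $\ell_1,\dots,\ell_4$ for which these actions have the same sign homomorphism.

The products $\Omega_{\ell_1}\times\Omega_{\ell_2}$ and $\Omega_{\ell_3}\times\Omega_{\ell_4}$ are transitive, because their factors have coprime sizes. They are even, because their factors have odd sizes and equal signs. So they give connected even covers $O_1$ and $O_2$, of coprime degrees $d_1$ and $d_2$, in which $Z$ embeds.

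By Lemma 2.2, there is a connected cover $O_0$, of degree $d_0$ say, in which $Z$ and the given pieces embed disjointly. Every large $n$ can be written as $2d_0+n_1d_1+n_2d_2$ with $n_1,n_2\ge0$. Take two copies of $O_0$, $n_1$ copies of $O_1$ and $n_2$ copies of $O_2$. Their disjoint union is even. Cut each component along the surface in its copy of $Z$, which leaves it connected, and reglue by a single cyclic permutation. The result is a connected even cover of degree $n$ containing the given pieces. $\square$

## 4. An infinite cover with primitive monodromy

We now find elements of $\Gamma$ that will act in the same controlled way in all our representations.

Fix a handle, with surface $S$, and an integer $k\geq1$. By Theorem 3.1, there is a connected even cover $P$, of odd prime degree $p$, containing $k+2$ disjoint embedded lifts of the handle. Call their surfaces $S_a,S_b,S_1,\dots,S_k$. Let $\Omega_P$ be the corresponding $\Gamma$-set, and let $K$ now denote the kernel of the action on $\Omega_P$.

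Let $F$ be the free group on $a,c_1,\dots,c_k$. A path in $P$ *reads* an element of $F$, by recording its crossings with $S_a,S_1,\dots,S_k$. Crossings with $S_b$ are not recorded. As the union of the surfaces has connected complement, we have the following property.

$(*)$ *Any two points of $P$ over the basepoint are joined by a path that misses $S_b$ and reads any given element of $F$.*

For $x\in\Omega_P$, lifting loops at $x$ and reading them defines a homomorphism $w_x\colon K\to F$. Put
$$N=\bigcap_{x\in\Omega_P}\ker w_x.$$
This is normal in $\Gamma$. Each $\ker w_x$ is non-trivial, since it contains a finite index subgroup of a conjugate of $\pi_1(S)$. A non-trivial normal subgroup of the lattice $K$ has trivial centraliser, so any two such subgroups intersect non-trivially. Hence there is an element $h\ne1$ in $N$.

By Theorem 3.1 again, there is a connected cover $Q$, of prime degree $q\ne p$, containing disjoint embedded lifts of the handle and of an arc for $h$. Call its surface $S_b'$ and its $\Gamma$-set $\Omega_Q$. We may include in $Q$, disjointly, arcs for any further finite set of non-trivial elements.

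Apply Proposition 2.4 to $\Omega_P\sqcup\Omega_Q$. Attach the set $\mathbb Z$ to each point of $\Omega_P$, and a single point to each point of $\Omega_Q$. At $S_a$, put the gate $i\mapsto i+1$. At the pair $S_b,S_b'$, put the gate that exchanges $0\in\mathbb Z$ with the single point. We obtain an action $\rho_\infty$ on
$$\Omega_\infty=(\Omega_P\times\mathbb Z)\sqcup\Omega_Q.$$
Geometrically, let $P_\infty$ be the infinite cyclic cover of $P$ dual to $S_a$. The cover $O_\infty$ given by $\rho_\infty$ is obtained by cutting $P_\infty$ along one lift $B$ of $S_b$, cutting $Q$ along $S_b'$, and regluing crosswise. It is connected, since $P_\infty-B$ and $Q-S_b'$ are connected.

**Proposition 4.1.** *The group $\rho_\infty(N)$ contains every 3-cycle of $\Omega_\infty$.*

We need the following lemma. Let $\phi_x\colon K\to\mathbb Z$ be the exponent sum of $a$ in $w_x$.

**Lemma 4.2.** *For distinct $x,y\in\Omega_P$, there is a $\kappa\in K$ with $\phi_x(\kappa)\ne0$ and $\phi_y(\kappa)=0$.*

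*Proof.* We have $\phi_{\gamma x}(\gamma\kappa\gamma^{-1})=\phi_x(\kappa)$. So the $\phi_x$ all have the same non-zero image, and proportionality is a $\Gamma$-invariant equivalence relation on them. Suppose that the lemma fails. Since $p$ is prime, all the $\phi_x$ are then proportional, and hence equal up to sign. Equality is also an invariant relation, and it now has at most two classes. As $p$ is odd, the $\phi_x$ are all equal.

Let $\gamma$ be represented by a loop in $P$ at $x$ that reads $a$, and choose $e\geq1$ with $\gamma^e\in K$. Then
$$e\,\iota_S(\gamma)=\sum_{y\in\Omega_P}\phi_y(\gamma^e)=pe.$$
This is impossible, because $\iota_S(\gamma)$ is even. $\square$

*Proof of Proposition 4.1.* We first show that $\rho_\infty$ is primitive. Let $\sim$ be an invariant equivalence relation on $\Omega_\infty$, other than equality.

Take two distinct equivalent points. In an infinite transitive action, any finite set can be moved off any other (B. H. Neumann's lemma; see Section 3.3 of [8]). So we may assume that the points are $(x,i)$ and $(y,j)$, with $|i|$ and $|j|$ as large as we wish. If $x\ne y$, the element from Lemma 4.2 then fixes $(y,j)$ and sends $(x,i)$ to $(x,i')$, where $i'\ne i$. So, in all cases, two distinct points of $\{x\}\times\mathbb Z$ are equivalent.

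By $(*)$, some element of $\Gamma$ acts on $\{x\}\times\mathbb Z$ as the unit translation. Hence there is an $e\geq1$ with $(x,i)\sim(x,i+e)$ for all $i$. Again by $(*)$, each set $\{y\}\times\mathbb Z$ is a translate of $\{x\}\times\mathbb Z$. So there are finitely many equivalence classes. They define a connected finite cover $\bar O$ of $O$, which is covered by $O_\infty$.

Base $P_\infty$ at $(x,0)$. Under $\rho_\infty$, each element of $\pi_1(P_\infty)$ fixes $(x,i)$ for all sufficiently large $i$. It therefore preserves the class of $(x,0)$. So $P_\infty$ also covers $\bar O$.

The maps $P_\infty\to\bar O$ and $O_\infty\to\bar O$ agree at the basepoint, and hence on the connected set $P_\infty-B$. Thus the two copies of $S$ along which $O_\infty$ was glued have the same lift to $\bar O$. It follows that the map $Q-S_b'\to\bar O$ extends over $Q$. As $q$ is prime, $\bar O$ is either $Q$ or $O$. But $P_\infty$ cannot cover $Q$, since $h$ acts trivially on the fibre of $P_\infty$ and non-trivially on that of $Q$. So $\bar O=O$, and $\sim$ has a single class.

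Every element of $\rho_\infty(N)$ has finite support. Also, $\rho_\infty(h)\ne1$, because the arc for $h$ survives in $O_\infty$. By Theorem 3.3, $\rho_\infty(\Gamma)$ contains the finitary alternating group. This group is simple and has trivial centraliser. So it lies in the non-trivial normal subgroup $\rho_\infty(N)$. $\square$

## 5. Simple quotients and the number of covers

We treat three kinds of target at once. In each case we specify a class of *spaces* $V$, a sum $\perp$, a basic space $U$ and a group $X(V)$.

- **Alternating groups.** A space is a finite set, its dimension is its size, and $\perp$ is disjoint union. The space $U$ is a point, and $X(V)={\rm Alt}(V)$.
- **Classical groups.** Fix a finite field and one of the linear, unitary, symplectic or orthogonal types. A space is a vector space with a non-degenerate form of that type, or with no form in the linear case. Orthogonal spaces in characteristic 2 have even dimension. The sum is the orthogonal direct sum. The space $U$ is a hyperbolic plane in the symplectic case and in the orthogonal case in characteristic 2, and otherwise it has dimension one. The group $X(V)$ is the derived subgroup of the isometry group.
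- **Elementary groups.** A space is $R^n$ with its standard basis, $U=R$, and $X(R^n)={\rm EL}_n(R)$.

Every finite simple group of large rank is $X(V)$ modulo its centre, for a space $V$ of one of the first two kinds; see [23]. We regard $X(V)$ as the subgroup of $X(V\perp V')$ that acts trivially on $V'$.

**Lemma 5.1.** *The following hold whenever $V$ has dimension at least 10.*

*(i) $X(V)$ is generated by $k_0$ elements, where $k_0=2$ in the first two cases, and $k_0$ depends only on $R$ in the third.*

*(ii) An even permutation of mutually isomorphic summands of $V$ lies in $X(V)$.*

*(iii) A non-trivial even permutation of summands isomorphic to $U$ normally generates $X(V)$.*

*(iv) $X(V\perp V_1)$ and $X(V\perp V_2)$ generate $X(V\perp V_1\perp V_2)$.*

*Proof.* For alternating groups, these facts are standard.

For classical groups, $X(V)$ is quasisimple. So (i) follows from [22], and (iii) holds because the permutation is not scalar. Part (ii) holds because an even permutation is a product of commutators of permutations.

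For (iv), choose a hyperbolic pair $e,f$ in $V$. In the linear case, choose a vector $e$ and a functional $f$ on $V$ with $f(e)=1$. The stabilisers of $\langle e\rangle$ and $\langle f\rangle$ in $X(V\perp V_1\perp V_2)$ are opposite parabolic subgroups. The subgroup generated by their unipotent radicals is normalised by their common Levi factor. So it is normal, and hence it is the whole group. Modulo a group of transvections lying in $X(V)$, each radical is naturally the additive group of the complement of the pair, or of its dual. It is therefore generated by its intersections with $X(V\perp V_1)$ and $X(V\perp V_2)$.

For elementary groups, (ii) holds because ${\rm EL}_n(\mathbb Z)={\rm SL}(n,\mathbb Z)$. The identity $[e_{ij}(r),e_{jl}(s)]=e_{il}(rs)$ gives (iv). It also shows that ${\rm EL}_n(R)$ is generated by $A_n$ and the $e_{12}(r)$, where $r$ is $1$ or a generator of $R$. This gives (i). A normal subgroup as in (iii) contains $A_n$. So it contains $e_{13}(r)e_{12}(-r)$ for every $r$. The commutator of this with $e_{34}(1)$ is $e_{14}(r)$, which proves (iii). $\square$

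Theorems 1.1 and 1.4 will follow from the next result.

**Theorem 5.2.** *There is an $n_0$ such that $\Gamma$ surjects onto $X(V)$ whenever $\dim V\ge n_0$. In the first two cases, $n_0$ depends only on $O$. In the third, it depends only on $O$ and $R$.*

*Proof.* Carry out the construction of Section 4 with $k=k_0+2$. Fix $x\in\Omega_P$, and put
$$\Delta=\Omega_Q\ \cup\ \big((\Omega_P-\{x\})\times\{1,\dots,10\}\big)\subset\Omega_\infty.$$
For each $u\in\Delta\cup\{(x,2)\}$, Proposition 4.1 gives an $h_u\in N$ for which $\rho_\infty(h_u)$ is the 3-cycle $(x,0)\mapsto(x,1)\mapsto u\mapsto(x,0)$. Fix a path from $o$ to each $h_uo$. Let $L\geq10$ be an odd upper bound for the number of times that any of these paths crosses a sheet of $S_a,S_b,S_1,\dots,S_k$. Put $m=3(2p+1)L$, which is odd. None of these choices depends on $V$ or on the field.

*Step 1: decomposing $V$.* Write $\dim V=n\dim U$. As $2q$ is invertible modulo $p$, there is an even $j$ with $2\le j\le2p$ and $jq\equiv n\pmod p$. For large $n$, we have
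$$V\cong W^p\perp(U^j)^q,\qquad\text{where}\qquad W=U_0\perp\dots\perp U_{m-1}\perp W',$$
each $U_i$ is a copy of $U$, and $\dim W'\geq10$. In the orthogonal cases there are two isometry classes in each dimension, distinguished by the discriminant or the Arf invariant. Both arise from a suitable choice of $W'$, because $p$ is odd.

*Step 2: the representation.* Attach a copy $W_y$ of $W$ to each $y\in\Omega_P$, and a copy of $U^j$ to each point of $\Omega_Q$. The sum of these is $V$. Call the indices $3L,6L,\dots,3jL\in\mathbb Z/m$ the *sites*. Use the following gates.

- At $S_a$, the automorphism $a$ of $W$ that sends each $U_i$ to $U_{i+1}$, with indices modulo $m$, and fixes $W'$.
- At $S_1,\dots,S_k$, elements $c_1,\dots,c_k$ of $X(U_0\perp W')$, the first $k_0$ of which generate that group.
- At the pair $S_b,S_b'$, the automorphism $b$ of $W\perp U^j$ that exchanges $U_{3iL}$ with the $i$th summand of $U^j$, for $1\le i\le j$.

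Let $\rho$ be the action given by Proposition 2.4, and put $G=\rho(\Gamma)$. Since $m$ is odd, $j$ is even and $P$ is even, Lemma 5.1(ii) shows that the gates and $\rho_0(\Gamma)$ lie in $X(V)$. So $G\le X(V)$.

The conjugates of $X(U_0\perp W')$ by powers of $a$ are the groups $X(U_i\perp W')$. Hence, by Lemma 5.1(iv),
$$\langle a,c_1,\dots,c_k\rangle=X(W).\tag{2}$$

*Step 3: the elements $\rho(h_u)$.* Give each summand a *height* in $\mathbb Z/m$. Each copy of $U_i$ has height $i$, each copy of $W'$ has height $0$, and the $i$th summand of each $U^j$ has height $3iL$. The labels coming from $a$ change heights by at most one. All other labels preserve heights, as does $\rho_0$. The labels coming from the $c_i$ act only at height $0$, and those coming from $b$ act only at the sites. By (1), $\rho(h_u)$ is the product of at most $L$ labels and $\rho_0(h_u)$.

A summand whose height is at distance more than $L$ from every site is never affected by $b$. So $h_u$ acts on it as it would if $b$ were omitted. That action is trivial, because $h_u\in N$.

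A summand whose height is within $L$ of a site never reaches height $0$ or another site. So it moves exactly as the corresponding point of $\Omega_\infty$ moves under $\rho_\infty(h_u)$, with that site playing the part of $0\in\mathbb Z$.

Thus $\rho(h_u)$ is a product of $j$ disjoint 3-cycles of copies of $U$. There is one at each site, and each is a copy of $\rho_\infty(h_u)$.

*Step 4: generation.* Let $y,y'\in\Omega_P$ and $f\in F$. By $(*)$ and (1), some element of $G$ maps $W_y$ to $W_{y'}$ by the automorphism $f(a,c_1,\dots,c_k)$, and maps the sum of the remaining summands to the sum of the remaining summands.

Taking $y=y'=x$ and using (2), we see that $G\cap X(W_x)$ is normal in $X(W_x)$. By Step 3, it contains $\rho(h_{(x,2)})$. So $G\geq X(W_x)$, by Lemma 5.1(iii). It follows that $G\geq X(W_y)$ for every $y$.

For $u\in\Delta$, let $V_u$ be the sum of the $j$ copies of $U$ that correspond to $u$, one at each site. The permutation $\rho(h_u)$ carries $W_x$ to the space obtained from $W_x$ by deleting the summands at the sites and adding $V_u$. Both spaces contain the copy of $W'$ in $W_x$. So $G\geq X(W_x\perp V_u)$, by Lemma 5.1(iv).

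Let $V'$ be the sum of $W_x$ and all the $V_u$. Repeated use of Lemma 5.1(iv) gives $G\geq X(V')$. The space $V'$ contains every summand attached to $\Omega_Q$, and it shares a summand of dimension at least 10 with each $W_y$. Further applications of Lemma 5.1(iv) give $G=X(V)$. $\square$

*Proof of Theorems 1.1 and 1.4.* Only the last statement of Theorem 1.1 remains. When choosing $Q$, include arcs for the given elements, disjoint from $S_b'$. Each of these elements then carries some copy of $U^j$ in $V$ to a subspace, or subset, that meets it trivially. So its image in $X(V)$ is not central. $\square$

*Proof of Theorem 1.2.* Use the construction above with $V$ a set of $n$ points. The resulting cover $\tilde O$ has degree $n$ and monodromy $A_n$. It is assembled from $|W|=(n-jq)/p$ copies of $P$ and $j$ copies of $Q$.

In all but $j$ of the copies of $P$, the handle containing $S_b$ is untouched. So $\tilde O$ contains $|W|-j$ disjoint two-sided surfaces whose union has connected complement. Hence $\pi_1(\tilde O)$ surjects onto a free group of that rank. This proves (ii).

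The last two gates $c_{k-1},c_k$ are arbitrary even permutations of a set of size $|W|-m+1$. Fix a point of $W_x$. By $(*)$, its stabiliser in $\Gamma$ determines its stabiliser in $F$. By (2), this determines the $F$-set $W$ up to isomorphism. So each subgroup of $\Gamma$ arises from at most $|W|!$ choices of the two gates. Each cover corresponds to at most $n$ subgroups. The number of inequivalent covers is therefore at least
$$\frac{\big((|W|-m+1)!\big)^2}{4n\,|W|!}=n^{(1/p-o(1))n}.\qquad\square$$

## 6. Other geometries

Dimension three entered the proof only through Theorem 2.1. The arguments apply unchanged to a lattice in ${\rm Isom}(\mathbb H^d)$, for any $d\geq2$, provided that $\Gamma_0$ satisfies Theorem 2.1(i) and has a subgroup acting cocompactly on a geodesic hyperplane and preserving its sides. That hyperplane takes the place of $\tilde S$.

When $d=2$, the retraction property follows from theorems of M. Hall and Scott (see [18]), and we may use the axis of any hyperbolic element. Cocompact arithmetic lattices of simplest type have such hyperplanes, and they have the retraction property by [3]. We therefore have the following.

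**Theorem 6.1.** *Theorems 1.1, 1.2 and 1.4 also hold for finite-area hyperbolic 2-orbifolds, and for closed arithmetic hyperbolic orbifolds of simplest type in every dimension.*

*Proof of Theorem 1.5.* The hyperbolic case is Theorem 1.1. If the geometry is $\mathbb H^2\times\mathbb E$ or $\widetilde{{\rm PSL}_2(\mathbb R)}$, then $\pi_1(O)$ surjects onto a cocompact lattice in ${\rm Isom}(\mathbb H^2)$ (see [21]), and Theorem 6.1 applies. For the other five geometries, $\pi_1(O)$ has a soluble normal subgroup of finite index. This subgroup dies in every non-abelian simple quotient, so there are only finitely many such quotients. $\square$

We have not estimated the threshold $r$ in Theorem 1.1. It depends on the indices of the subgroups supplied by Theorem 2.1(i).
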